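\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\UST}{\textsf{UST}}

\title{Nearly Optimal Universal Steiner Trees for Minor Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spanning tree $T$ of a rooted weighted graph is a universal Steiner tree with stretch $\alpha$ if every set of vertices is connected to the root inside $T$ at cost at most $\alpha$ times optimal. Filtser used sparse covers to obtain stretch $O_r(\log n)$ in $K_r$-minor free graphs when $T$ need not be a subgraph. He asked whether excluding a minor helps for actual spanning trees, where the best bound was the $O(\log^7 n)$ that holds for all graphs.

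We show that every $n$-vertex $K_r$-minor free graph has a universal Steiner tree with stretch $O_r(\log n\cdot(\log\log n)^6)$. Up to the $\log\log n$ factors, this matches the $\Omega(\log n)$ lower bound for series-parallel graphs. The tree is found in deterministic polynomial time, and it can be made a $(1+\eps)$-approximate shortest path tree as well. As a consequence, a single spanning tree solves oblivious single-sink buy-at-bulk with the same ratio, for all demands and all concave cost functions at once.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider a weighted graph $G=(V,E,w)$ with a root $o$. For a set of terminals $S\ni o$, let $\OPT_S$ be the minimum weight of a tree in $G$ containing $S$. In the universal Steiner tree problem, introduced by Jia et al.\ \cite{JLNRS05}, we must commit to one spanning tree before $S$ is known.

\begin{definition}[Universal Steiner Tree]
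Let $T$ be a spanning tree of $G$, and let $T\{S\}$ be its smallest subtree containing $S$. We call $T$ a universal Steiner tree (\UST) with stretch $\alpha$ if $w(T\{S\})\le\alpha\cdot\OPT_S$ whenever $o\in S\subseteq V$.
\end{definition}

A \UST\ is in particular an online Steiner tree algorithm. Hence the lower bound of Imase and Waxman \cite{IW91} shows that stretch $\Omega(\log n)$ is unavoidable, even in $K_4$-minor free graphs.

In the easier \emph{metric} version, $T$ may join any two vertices by a direct edge whose weight is their distance. Here stretch $O(\log^2n)$ is possible in general \cite{GHR06}. Sparse covers give $O(\log n)$ for planar graphs \cite{BLT14}, and the covers of Filtser \cite{Fil24} give $O(r^4\log n)$ for $K_r$-minor free graphs.

Much less is known when $T$ has to be a subgraph. Busch et al.\ \cite{BDRRS12} obtained stretch $2^{O(\sqrt{\log n})}$ in general, and $O_r(\log^{18}n)$ for $K_r$-minor free graphs. Both bounds were superseded by the $O(\log^7n)$ of Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman \cite{BCFHHR23}, which holds for every graph. These results go through hierarchies of sparse partitions with strong diameter, and even trees have no such partitions with constant parameters \cite{Fil20}. Filtser \cite[open question 3]{Fil24} asked whether topological structure can be used to improve the stretch, in minor free or even in planar graphs. We answer this question, and determine the optimal stretch up to $\log\log n$ factors.

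\begin{theorem}[\UST\ for Minor Free Graphs]\label{thm:main}
Let $G$ be a connected weighted $K_r$-minor free graph with $n\ge4$ vertices and root $o$, and let $\eps\in(0,1]$. Then $G$ has a \UST\ $T$ with stretch
\[
O_r\Bigl(\eps^{-3}\cdot\log n\cdot\log^6\tfrac{\log n}{\eps}\Bigr)
\]
such that $d_T(x,o)\le(1+\eps)\cdot d_G(x,o)$ for every vertex $x$. For fixed $r$, the tree is computable in deterministic polynomial time.
\end{theorem}

Thus in a minor free graph, insisting on a subgraph changes the worst case stretch by at most a $(\log\log n)^{O(1)}$ factor. We do not know how to remove this factor. The dependence on $r$ is cubic in the constant of the Robertson--Seymour structure theorem, so it is polynomial in $r$ by \cite{GSW25}. Table~\ref{tab:ust} compares the bounds.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Family}&\textbf{Stretch}&\textbf{Subgraph?}&\textbf{Ref}\\\hline
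General&$O(\log^2n)$&no&\cite{GHR06}\\
&$2^{O(\sqrt{\log n})}$&yes&\cite{BDRRS12}\\
&$O(\log^7n)$&yes&\cite{BCFHHR23}\\\hline
Pathwidth $k$&$O(k^8\log n)$&yes&\cite{BCFHHR23}\\\hline
$K_r$-minor free&$O(r^4\log n)$&no&\cite{Fil24}\\
&$O_r(\log^{18}n)$&yes&\cite{BDRRS12}\\
&$O_r(\log n\cdot(\log\log n)^6)$&yes&Theorem~\ref{thm:main}\\
&$\Omega(\log n)$ for $r\ge4$&either&\cite{IW91}\\\hline
\end{tabular}
\caption{\small Bounds on the stretch of universal Steiner trees.}\label{tab:ust}
\end{table}

\subsection{Oblivious Buy-at-Bulk}

In single-sink buy-at-bulk, each vertex in a multiset of demands sends one unit of flow to $o$. An edge $e$ that carries $k$ units costs $f(k)\cdot w(e)$, where $f$ is concave and non-decreasing, and $f(0)=0$. An oblivious solution fixes the paths without knowing the demands or $f$. In minor free graphs, ratio $O_r(\log n)$ is achievable, even with many sinks \cite{SBI11,Fil24}, but the paths need not form a tree. For a single sink we obtain almost the same ratio with a tree, so each vertex forwards all of its traffic to one fixed neighbor.

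\begin{corollary}\label{cor:bab}
Every connected weighted rooted $K_r$-minor free graph with $n\ge4$ vertices has a spanning tree that is an $O_r(\log n\cdot(\log\log n)^6)$-approximation for single-sink buy-at-bulk, simultaneously for all demands and all functions $f$ as above.
\end{corollary}

\subsection{Related Work}

For a \emph{fixed} set of terminals, trees that are both light and close to a shortest path tree are classical \cite{KRY95,AHHKK95}. For \emph{fixed} demands, one tree approximates all concave costs \cite{GE03,GP12}. Conroy and Filtser \cite{CF25} improved the sparsity of the constant padding covers of \cite{Fil24}, with weak diameter. Elkin and Shabat \cite{ES26} recently derived spanning tree covers from strong covers. Those consist of many trees, whereas we are allowed only one.

We borrow several ideas. Interpolating between the algorithms of Prim and Dijkstra goes back to \cite{AHHKK95}. Our potentials are related to the shifted starting times of \cite{MPX13}, which also underlie \cite{BCFHHR23}, and to the cones of \cite{EEST08}. The rescaled lengths in Section~\ref{sec:tree} are a discrete form of the quasihyperbolic metric \cite{GP76}. The separator lemma in Section~\ref{sec:sep} is a variant of the path separators of Abraham and Gavoille \cite{AG06}, and its proof uses the techniques of \cite{Epp03,DMW17}. See \cite{Le26} for another recent variant.

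\section{Preliminaries}

Logarithms are in base $2$, and $O_r$ hides factors that depend only on $r$. Edge weights are positive, since edges of weight zero can be contracted. We write $d$ for the shortest path metric of $G$, and $\Delta$ for its diameter. A function $g$ on $V$ is \emph{$s$-Lipschitz} if $|g(x)-g(y)|\le s\cdot d(x,y)$ for all $x,y$. A single vertex counts as a path. A \emph{root path} in a rooted tree is a path that ends at the root.

A \emph{tree decomposition} of a graph assigns a bag of vertices to each node of a tree, so that each edge lies in some bag, and the bags containing any given vertex form a nonempty subtree. Every clique lies in some bag. The \emph{torso} of a bag $X$ is obtained from the graph induced by $X$ by turning the intersection of $X$ with each neighboring bag into a clique. A tree with nonnegative node weights has a \emph{centroid}, which is a node whose removal leaves components of at most half the total weight.

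\section{Technical Overview}

\paragraph*{Growing the tree in rounds.}
We do not use partition hierarchies. Instead we grow $T$ from the root in $L=O(\log n)$ rounds. Every two rounds we add a balanced separator of each component that remains outside the tree. The question is how the new vertices should reach the old tree.

There are two obvious rules. Dijkstra's rule follows a shortest path to the root. Then a vertex with many close neighbors may send each of them along a different long path. Prim's rule goes to the nearest tree vertex. Then detours compound, and a vertex may be carried away by a factor exponential in $L$.

\paragraph*{Nested potentials.}
We use a sequence of potentials $\phi^1,\phi^2,\dots$. Each is the minimum of two terms: the previous potential plus an allowance that grows with every round, and a slightly steeper cone around the current tree. A vertex descends the steepest cone that is tight at it, and the index of this cone is its \emph{type}. The allowances halve from one type to the next, while the slopes grow only by a factor $1+a$, where $a\approx\eps/\log L$. Consequently only about $\log L$ types matter at any one scale, and their slopes are almost equal.

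The main estimate is Lemma~\ref{lem:key}. Suppose that the root path of $x$ first encounters type at most $t$ on a part of the tree built in round $j$. Then $x$ was at distance $\Omega((j-i)\eta_t)$ from the tree after every earlier round $i$, where $\eta_t$ is the scale of type $t$. A Steiner tree containing $x$ has to cover this distance, and we charge it there. The lemma also bounds the length of the path until its type drops below $t$. This bound is governed by the number of rounds that $x$ spends near scale $\eta_t$, and these numbers sum to $L\cdot\log^{O(1)}L$ over all $t$.

\paragraph*{Separators.}
The charging needs each round to add few long paths near any given place. If the separator could be made of a few descent paths, this would be immediate. But a minor free graph may be a grid with an apex vertex, in which every descent path goes straight to the apex.

We therefore allow short \emph{links} between descent paths, and require sparsity only locally. Locality refers to the metric in which lengths are divided by the distance to the current tree. The main estimate implies that the relevant parts of root paths are short in this metric, so local sparsity suffices. To obtain it, we first add a bounded number of apices to the tree. After that, \emph{every} spanning tree of a component contains a separator made of a bounded number of paths. We apply this to a breadth first search tree that alternates between short steps and whole descent trees.

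\section{From Sparse Selections to Universal Steiner Trees}\label{sec:meta}

This section applies to an arbitrary connected graph. Sections~\ref{sec:pot} and~\ref{sec:tree} describe a process that grows a tree, leaving open which paths are added in each round. Sections~\ref{sec:paths} and~\ref{sec:charge} prove a meta theorem (Theorem~\ref{thm:meta}), which says that any sparse choice gives a good \UST.

Fix $\eps\in(0,1]$ and a number of rounds $L\ge2$. Set
\[
m=2\lceil\log(L/\eps)\rceil+12,\qquad a=\frac{\eps}{2m},\qquad\delta=\frac a{100},
\]
and for integers $t\ge0$ set
\[
s_t=(1+a)^t,\qquad c_t=4\Delta\cdot2^{-t},\qquad\eta_t=c_t/s_t .
\]
Since $2^m\ge4096(L/\eps)^2\ge200mL/\eps$, and $(1+a)^m\le e^{\eps/2}$, we have
\begin{equation}\label{eq:param}
L\cdot2^{-m}\le\delta,\qquad s_{t+m}\le e^{\eps/2}s_t\le2s_t,\qquad 2\eta_{t+1}\le\eta_t\le3\eta_{t+1}.
\end{equation}
Let $U_j$ be the vertex set of the tree after round $j$, so that $\{o\}=U_0\subseteq U_1\subseteq\dots\subseteq U_L$. Write $D_j(x)=d(x,U_j)$. The \emph{level} of a vertex is the first $j$ for which it belongs to $U_j$.

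\subsection{Potentials}\label{sec:pot}

Let $\phi^t_j\equiv0$ if $t=0$ or $j=0$. For $t\ge1$ and $1\le j\le L$, define
\begin{equation}\label{eq:phi}
\phi^t_j(y)=\min\Bigl\{\ \phi^{t-1}_j(y)+j\,c_t\ ,\ \ \min_{u\in U_{j-1}}\bigl(\phi^t_{j-1}(u)+s_t\,d(y,u)\bigr)\Bigr\}.
\end{equation}
These functions depend only on $U_0,\dots,U_{j-1}$, so they are available when round $j$ begins.

\begin{lemma}\label{lem:basic}
The function $\phi^t_j$ is $s_t$-Lipschitz. For $u\in U_{j-1}$ we have $\phi^t_j(u)=\phi^t_{j-1}(u)$. For $t\ge1$ we have $0\le\phi^t_j-\phi^{t-1}_j\le jc_t$.
\end{lemma}
\begin{proof}
The Lipschitz bound follows by induction on $t$, and the bound $\phi^t_j-\phi^{t-1}_j\le jc_t$ is immediate.

We show $\phi^t_j\ge\phi^t_{j-1}$ by induction on $t$. The first term in \eqref{eq:phi} is at least $\phi^{t-1}_{j-1}(y)+(j-1)c_t\ge\phi^t_{j-1}(y)$. The second is at least $\phi^t_{j-1}(y)$ by the Lipschitz bound. If $y\in U_{j-1}$, the choice $u=y$ gives equality.

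Finally we show $\phi^t_j\ge\phi^{t-1}_j$ by induction on $j$. Only the second term needs checking. For $u\in U_{j-1}$,
\begin{equation}\label{eq:gap}
\phi^t_{j-1}(u)+s_td(y,u)\ \ge\ \phi^{t-1}_j(u)+s_td(y,u)\ \ge\ \phi^{t-1}_j(y)+a\,d(y,u).\qedhere
\end{equation}
\end{proof}

The \emph{type} of $y\notin U_{j-1}$ in round $j$ is the largest $\tau\ge1$ for which the second term in \eqref{eq:phi} attains $\phi^\tau_j(y)$. It exists. Indeed, for $\tau=1$ the second term is at most $s_1d(y,o)\le c_1$, and by \eqref{eq:gap} it cannot attain the minimum once $Lc_\tau/a$ is below the smallest edge weight. Fix a vertex $u$ that attains the second term at the type of $y$. The \emph{successor} of $y$ in round $j$ is the next vertex on a shortest path from $y$ to $u$.

Put $\phi_j=\lim_{t\to\infty}\phi^t_j$, and define the \emph{excess}
\[
e^t_j=\frac{\phi_j-\phi^t_j}{s_t}.
\]

\begin{lemma}\label{lem:excess}
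The following hold for all $t\ge0$ and $0\le j\le L$.
\begin{enumerate}
\item[(a)] $0\le e^t_j\le j\eta_t$. If $y\notin U_{j-1}$ has type at most $t$ in round $j$, then $e^t_j(y)=j\eta_t$.
\item[(b)] $|e^t_j(x)-e^t_j(y)|\le3d(x,y)+\delta\eta_t$ for all $x,y$.
\end{enumerate}
Moreover, let $y\notin U_{j-1}$ have type $\tau$ and successor $y'$ in round $j$. Then:
\begin{enumerate}
\item[(c)] $\phi_j(y)-\phi_j(y')\ge s_\tau w(y,y')$, and either $y'\in U_{j-1}$ or $y'$ has type at least $\tau$.
\item[(d)] $\eta_\tau\le4D_{j-1}(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Use Lemma~\ref{lem:basic} and $\sum_{t'>t}c_{t'}=c_t$. At indices above the type of $y$, the minimum in \eqref{eq:phi} is the first term.

(b) Write $s_te^t_j=(\phi^{t+m}_j-\phi^t_j)+(\phi_j-\phi^{t+m}_j)$. By \eqref{eq:param}, the first summand is $3s_t$-Lipschitz, and the second lies between $0$ and $Lc_{t+m}\le\delta c_t$.

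(c) At index $\tau$, the second term of \eqref{eq:phi} at $y'$ is at most $\phi^\tau_j(y)-s_\tau w(y,y')$. By the Lipschitz bound, $\phi^\tau_j(y')$ is at least this number. So both are equal to it, which proves the claim about the type. By (a),
\[
\phi_j(y')\le\phi^\tau_j(y')+jc_\tau=\phi_j(y)-s_\tau w(y,y').
\]

(d) Let $u\in U_{j-1}$ be nearest to $y$. Then $e^\tau_j(u)=e^\tau_{j-1}(u)\le(j-1)\eta_\tau$, while $e^\tau_j(y)=j\eta_\tau$. By (b), $(1-\delta)\eta_\tau\le3D_{j-1}(y)$.
\end{proof}

\subsection{The tree}\label{sec:tree}

Consider round $j$ and a connected component $C$ of $G\setminus U_{j-1}$. We use two kinds of paths.
\begin{itemize}
\item The \emph{spoke} from $y\in C$ follows successors until it reaches $U_{j-1}$. It does reach this set, since $\phi_j$ strictly decreases along it.
\item A \emph{link} is a path $P$ in $G[C]$ with $w(P)\le\delta\cdot D_{j-1}(v)$ for every vertex $v$ of $P$.
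\end{itemize}
Give each edge $\{u,v\}$ of $G[C]$ the \emph{rescaled length}
\[
\lambda_j(u,v)=\min\left\{1,\ \frac{2\,w(u,v)}{\delta\cdot\min\{D_{j-1}(u),D_{j-1}(v)\}}\right\}.
\]
Rescaled distances are always measured inside $G[C]$.

\begin{definition}[Sparse Selection]
A selection in $C$ is a family of spokes and links in which every link shares a vertex with some spoke of the family. It is $p$-sparse if for every $x\in C$ and $\Lambda\ge1$, at most $p\Lambda$ of its members contain a vertex at rescaled distance at most $\Lambda$ from $x$.
\end{definition}

In round $j$ we choose a selection in every component, and obtain $U_j$ by adding all vertices of the selected paths to $U_{j-1}$. The parent of a new vertex that lies on a selected spoke is its successor. The other new vertices take their parents from a shortest path forest in the union of the selected links, rooted at the vertices that lie on selected spokes. This defines a tree $T\subseteq G$ rooted at $o$.

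\begin{theorem}[From sparse selections to \UST]\label{thm:meta}
Suppose that all selections are $p$-sparse and that $U_L=V$. Then $T$ is a \UST\ with stretch $O(p\cdot L\cdot\eps^{-3}\log^6\frac L\eps)$, and $d_T(x,o)\le(1+\eps)d(x,o)$ for every $x$.
\end{theorem}

We assume these hypotheses for the rest of the section. Write $\phi^t,\phi,e^t$ for $\phi^t_L,\phi_L,e^t_L$. By Lemma~\ref{lem:basic}, on $U_j$ they agree with $\phi^t_j,\phi_j,e^t_j$.

\subsection{Properties of root paths}\label{sec:paths}

The \emph{route} of a vertex $z$ of level $j\ge1$ is the path in $T$ from $z$ to its first ancestor in $U_{j-1}$. We call $j$ the level of the route. Its \emph{pivot} is its first vertex that lies on a spoke selected in round $j$. The part before the pivot, possibly trivial, is the \emph{slide}, and the rest is the spoke from the pivot. A vertex with a nontrivial slide lies on a link that meets a selected spoke. Hence the length $\sigma$ of the slide satisfies
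\begin{equation}\label{eq:slide}
\sigma\le\delta\cdot D_{j-1}(z).
\end{equation}
The \emph{type} of the route is the type of its pivot in round $j$. Each root path splits into routes of decreasing levels. If $v$ is a vertex of a route other than its last, then the route of $v$ is a suffix of it. By Lemma~\ref{lem:excess}(c), the type of this suffix is at least as large.

\begin{lemma}\label{lem:route}
Consider a route from $z$ to $z'$ with length $h$ and type $\tau$. Then $\phi(z)-\phi(z')\ge(1-14\delta)s_\tau h$. For every $t<\tau$, we have $e^t(z)-e^t(z')\ge\frac a2h$.
\end{lemma}
\begin{proof}
Let $j$ be the level and $y$ the pivot. Write $h=\sigma+b$, where $\sigma$ is the length of the slide. By \eqref{eq:slide}, $\sigma\le\delta(\sigma+b)$, and so $\sigma\le2\delta b$. Lemma~\ref{lem:excess}(c),(d) give $\phi(y)-\phi(z')\ge s_\tau b$ and $\eta_\tau\le4b$. Since $\phi=\phi^\tau+s_\tau e^\tau$, Lemma~\ref{lem:excess}(b) gives
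\[
\phi(y)-\phi(z)\le s_\tau(4\sigma+\delta\eta_\tau)\le12\delta s_\tau b .
\]
Therefore $\phi(z)-\phi(z')\ge(1-12\delta)s_\tau b\ge(1-14\delta)s_\tau h$.

For $t<\tau$, subtract $\phi^t(z)-\phi^t(z')\le s_th$ and divide by $s_t$. This gives
\[
e^t(z)-e^t(z')\ge\bigl((1+a)(1-14\delta)-1\bigr)h\ge\tfrac a2h.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:shallow}
For every vertex $x$, $d_T(x,o)\le(1+\eps)d(x,o)$.
\end{lemma}
\begin{proof}
Let $x\ne o$ and $h=d_T(x,o)$. Let $\tau$ be the least type of a route on the root path of $x$. By Lemma~\ref{lem:excess}(d), $\eta_\tau\le4h$. All potentials vanish at $o$, so Lemma~\ref{lem:route} gives
\[
(1-14\delta)s_\tau h\ \le\ \phi(x)\ \le\ \phi^{\tau+m}(x)+Lc_{\tau+m}\ \le\ s_{\tau+m}d(x,o)+\delta c_\tau .
\]
Dividing by $s_\tau$, we get $(1-18\delta)h\le e^{\eps/2}d(x,o)$. The lemma follows because $18\delta\le\eps/100$ and $e^{\eps/2}\le1+0.7\eps$.
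\end{proof}

For $t\ge0$, let $z_t(x)$ be the starting vertex of the first route of type at most $t$ on the root path of $x$. If there is no such route, let $z_t(x)=o$. Put $\ell_t(x)=d_T(x,z_t(x))$. For $g>0$ define
\[
\theta_x(g)=\min\Bigl\{L,\ \min_{0\le i\le L}\bigl(i+g\cdot D_i(x)\bigr)\Bigr\}.
\]
This is the time at which $x$ is reached if every vertex, once it joins the tree, spreads outward by $1/g$ per round. It is non-decreasing in $g$ and lies in $[0,L]$.

\begin{lemma}\label{lem:key}
For every vertex $x$ and every $t\ge0$:
\begin{enumerate}
\item[(a)] $\ell_t(x)\le2L\eta_t/a$.
\item[(b)] If $z_t(x)$ has level $j\ge1$, then for all $i<j$,
\[
\tfrac a4\,\ell_t(x)+\tfrac12(j-i)\,\eta_t\ \le\ 4D_i(x).
\]
\item[(c)] For all $0\le i\le L$,
\[
\tfrac a4\,\ell_t(x)\ \le\ 3D_i(x)+\eta_t\Bigl(i+1-\theta_x\bigl(\tfrac a{4\eta_t}\bigr)\Bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
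Abbreviate $z=z_t(x)$, $\ell=\ell_t(x)$ and $\eta=\eta_t$. All routes before $z$ have type greater than $t$. By Lemma~\ref{lem:route}, $\frac a2\ell\le e^t(x)-e^t(z)$, and (a) follows from $0\le e^t\le L\eta$.

On $U_i$ we have $e^t\le i\eta$. Comparing $x$ with its nearest vertex in $U_i$ by Lemma~\ref{lem:excess}(b), we obtain for every $i$
\begin{equation}\label{eq:master}
\tfrac a2\,\ell\ \le\ 3D_i(x)+(i+\delta)\eta-e^t(z).
\end{equation}
The other two parts come from two lower bounds on $e^t(z)$.

(b) The pivot of the route of $z$ has excess exactly $j\eta$, by Lemma~\ref{lem:excess}(a). Thus $e^t(z)\ge(j-\delta)\eta-3\sigma$, where the slide has length $\sigma\le\delta D_{j-1}(z)\le\delta(D_i(x)+\ell)$. Substituting in \eqref{eq:master},
\[
\bigl(\tfrac a2-3\delta\bigr)\ell+(j-i-2\delta)\eta\ \le\ (3+3\delta)D_i(x),
\]
which implies (b).

(c) We claim that every vertex $v$ satisfies $e^t(v)\ge\min_{i'}\bigl(i'\eta+aD_{i'}(v)\bigr)$. The proof is by induction on the level $j$ of $v$. If $j=0$, or if $v$ has type at most $t$ in round $j$, then $e^t(v)=j\eta$ and we take $i'=j$. Otherwise, follow the round $j$ spoke from $v$, whether or not it was selected. Say it has length $b$ and ends at $u\in U_{j-1}$. By Lemma~\ref{lem:excess}(c), $\phi(v)-\phi(u)\ge s_{t+1}b$, whereas $\phi^t(v)-\phi^t(u)\le s_tb$. So $e^t(v)\ge e^t(u)+ab$. As $D_{i'}(v)\le D_{i'}(u)+b$, the claim for $u$ implies the claim for $v$.

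Since $D_{i'}(z)\ge D_{i'}(x)-\ell$, the claim gives
\[
e^t(z)\ \ge\ \min_{i'}\bigl(i'\eta+\tfrac a4D_{i'}(z)\bigr)\ \ge\ \eta\cdot\theta_x\bigl(\tfrac a{4\eta}\bigr)-\tfrac a4\,\ell .
\]
Substituting in \eqref{eq:master} proves (c).
\end{proof}

Part (b) says that once a root path comes close to $U_{j-1}$, it must reach $z_t(x)$ soon. This makes the path short in the rescaled metric.

\begin{lemma}\label{lem:rescaled}
Suppose that $z=z_t(x)$ has level $j\ge1$. Then the path of $T$ from $x$ to $z$ avoids $U_{j-1}$, and its $\lambda_j$-length is at most $32m/(a\delta)$.
\end{lemma}
\begin{proof}
Levels do not increase toward the root, so the path avoids $U_{j-1}$. Every vertex $v$ on it has $z_t(v)=z$, because a suffix of a route of type greater than $t$ also has type greater than $t$. Lemma~\ref{lem:key}(b) with $i=j-1$ gives $D_{j-1}(v)\ge\frac a{16}(\ell_t(v)+\eta_t)$.

Consider an edge of the path from $v$ to its parent $v'$. As $\min\{1,\xi\}\le\log(1+\xi)$ for $\xi\ge0$,
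\[
\lambda_j(v,v')\ \le\ \frac{32}{a\delta}\min\Bigl\{1,\frac{w(v,v')}{\ell_t(v')+\eta_t}\Bigr\}\ \le\ \frac{32}{a\delta}\log\frac{\ell_t(v)+\eta_t}{\ell_t(v')+\eta_t}.
\]
The logarithms telescope. By Lemma~\ref{lem:key}(a) and \eqref{eq:param}, their sum is at most $\log(1+2L/a)\le m$.
\end{proof}

\subsection{Bounding the stretch}\label{sec:charge}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
By Lemma~\ref{lem:shallow}, it remains to bound the stretch. Fix terminals $S\ni o$ and an optimal Steiner tree $Q$. Regard each edge $e$ of $G$ as a segment of length $w(e)$. Then $D_i(q)$ and $\theta_q$ are defined for every point $q$ of $Q$, and $D_i$ is $1$-Lipschitz along $Q$.

A route on the root path of a terminal $x$ is a \emph{record} if its type is smaller than the types of all earlier routes. Cutting the root path at the start of each record splits it into \emph{legs}. The leg whose record has type $t$ runs from $z_t(x)$ to $z_{t-1}(x)$. If the record has level $j$, we call it a $(t,j)$-leg. The tree $T\{S\}$ is the union of all legs. We first group the legs, and then charge the groups to $Q$.

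\medskip\noindent\textbf{Grouping.}
Fix $(t,j)$, write $D=D_{j-1}$, and let $S_{t,j}$ be the set of terminals that have a $(t,j)$-leg. For $x\in S_{t,j}$ put $R(x)=\ell_{t-1}(x)$. The record ends in $U_{j-1}$, so
\begin{equation}\label{eq:DR}
D(v)\le R(x)\quad\text{for every vertex $v$ between $x$ and the end of the record.}
\end{equation}
Let $I_x$ be the initial segment of length $D(x)/4$ of the path from $x$ to $o$ in $Q$.

Repeatedly take an ungrouped $x\in S_{t,j}$ with maximum $R(x)$, and call it a \emph{leader}. Its group consists of all ungrouped $x'\in S_{t,j}$ with $I_{x'}\cap I_x\ne\emptyset$. The segments of different leaders are disjoint.

\begin{claim}\label{clm:group}
The union of the $(t,j)$-legs in the group of a leader $x$ has weight $O(pm/a^2)\cdot R(x)$.
\end{claim}
\begin{proof}
Let $x'$ be in the group. Then $d_Q(x,x')\le\frac14(D(x)+D(x'))\le\frac14(2D(x)+d_Q(x,x'))$, so $d_Q(x,x')\le\frac23D(x)$. All vertices on the $x$--$x'$ path in $Q$ therefore have $D\ge D(x)/3$. This path stays in one component of $G\setminus U_{j-1}$, and its rescaled length is at most $4/\delta$. By \eqref{eq:slide}, a slide has rescaled length at most $4$. Together with Lemma~\ref{lem:rescaled}, this shows that the slides and pivots of all records in the group are within rescaled distance
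\[
\Lambda=\frac4\delta+\frac{32m}{a\delta}+4=O(m/a^2)
\]
of $x$. At most $p\Lambda$ selected paths come this close to $x$. We account for weight at most $R(x)$ for each of them.

Every edge of a slide lies on one of these links. By the definition of a link and \eqref{eq:DR}, a link that contains such an edge has weight at most $R(x)$.

Assign each pivot to a selected spoke containing it. On each spoke, consider the first assigned pivot. The part of its leg that starts at this pivot has length at most $R(x)$. It follows the spoke to its end, and then continues up to the first route of type less than $t$. So it contains the corresponding part of every other leg assigned to this spoke.
\end{proof}

\noindent\textbf{Charging.}
For every $(t,j)$, each leader $x$ spreads the amount $R(x)$ uniformly over $I_x$, with density $4R(x)/D_{j-1}(x)$.

\begin{claim}\label{clm:density}
The total density at any point $q$ of $Q$ is $O(Lm^2/a)$.
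\end{claim}
\begin{proof}
Let $J$ be the set of pairs $(t,j)$ that charge $q$. Each does so through one leader. Put
\[
k_t=\theta_q\bigl(\tfrac{16}{\eta_t}\bigr)-\theta_q\bigl(\tfrac a{24\eta_t}\bigr)\ \ge\ 0 .
\]
By \eqref{eq:param}, any positive number lies in $O(\log\frac1a)=O(m)$ of the intervals $[\frac a{24\eta_t},\frac{16}{\eta_t}]$. Since $\theta_q$ is monotone with values in $[0,L]$,
\begin{equation}\label{eq:telescope}
\sum_tk_t=O(Lm).
\end{equation}

Consider $(t,j)\in J$ and its leader $x$. For $i<j$ we have $d_Q(q,x)\le D_i(x)/4$, and hence $\frac12D_i(x)\le D_i(q)\le2D_i(x)$. By Lemma~\ref{lem:key}(b),
\begin{equation}\label{eq:far}
D_i(q)\ge(j-i)\,\eta_t/16\qquad\text{for all }i<j .
\end{equation}
In particular $\theta_q(16/\eta_t)\ge j$. If $\theta_x(\frac a{12\eta_t})<j$, then this minimum is attained at some $i<j$, and so $\theta_q(\frac a{24\eta_t})\le\theta_x(\frac a{12\eta_t})$. Whether or not this is the case, $j-\theta_x(\frac a{12\eta_t})\le k_t$.

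Now apply Lemma~\ref{lem:key}(c) with index $t-1$ and $i=j-1$, and use $\eta_{t-1}\le3\eta_t$. We get $\frac a4R(x)\le3D_{j-1}(x)+3\eta_tk_t$. So the density contributed by $(t,j)$ is at most
\begin{equation}\label{eq:density}
\frac{48}a\Bigl(1+\frac{2\eta_tk_t}{D_{j-1}(q)}\Bigr).
\end{equation}

We sum the two terms separately. By \eqref{eq:far}, \eqref{eq:DR} and Lemma~\ref{lem:key}(a),
\[
\eta_t/16\ \le\ D_{j-1}(q)\ \le\ 2R(x)\ \le\ 12L\eta_t/a .
\]
For each $j$ this leaves $O(\log\frac La)=O(m)$ values of $t$. Hence $|J|=O(Lm)$.

For the second term, fix $t$, and let $j^*$ be the largest index with $(t,j^*)\in J$. Applying \eqref{eq:far} to $(t,j^*)$ gives
\[
\sum_{j\,:\,(t,j)\in J}\frac{\eta_t}{D_{j-1}(q)}\ \le\ \sum_{j=1}^{j^*}\frac{16}{j^*-j+1}\ =\ O(m).
\]
By \eqref{eq:telescope}, the sum of \eqref{eq:density} over $J$ is $O(Lm^2/a)$.
\end{proof}

By Claim~\ref{clm:density}, the amounts $R(x)$ of all leaders sum to $O(Lm^2/a)\cdot w(Q)$. By Claim~\ref{clm:group},
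\[
w(T\{S\})=O\bigl(pLm^3/a^3\bigr)\cdot w(Q)=O\bigl(pL\eps^{-3}m^6\bigr)\cdot\OPT_S .\qedhere
\]
\end{proof}

\section{Sparse Selections in Minor Free Graphs}

We now show that in a minor free graph, two rounds of $O_r(1)$-sparse selections halve the size of every component. Section~\ref{sec:sep} provides separators inside an arbitrary spanning tree. Section~\ref{sec:select} builds a spanning tree whose paths can be covered by sparse selections, and proves Theorem~\ref{thm:main}.

\subsection{Separators from arbitrary spanning trees}\label{sec:sep}

A graph is \emph{$k$-almost embeddable} if deleting at most $k$ \emph{apex} vertices leaves a graph $\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_{k'}$, with $k'\le k$, of the following form. The graph $\Gamma_0$ is drawn in a surface of Euler genus at most $k$, outside the interiors of $k'$ disjoint discs. The \emph{vortices} $\Gamma_1,\dots,\Gamma_{k'}$ are pairwise disjoint. The vertices common to $\Gamma_i$ and $\Gamma_0$ are its \emph{boundary vertices} $b_1,b_2,\dots$, and they appear in this order around the $i$th disc. Finally, $\Gamma_i$ has a path decomposition with bags $B(b_1),B(b_2),\dots$ of size at most $k$, where $b_l\in B(b_l)$.

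\begin{theorem}[Structure theorem \cite{RS03,DHK05}]\label{thm:RS}
For every $r$ there is $k$ such that every $K_r$-minor free graph has a tree decomposition whose torsos are $k$-almost embeddable. For fixed $r$, the decomposition and the almost embeddings can be found in polynomial time.
\end{theorem}

We also need a known fact about surfaces \cite{Epp03,DMW17}. It is usually stated for breadth first search trees, so we recall the proof.

\begin{lemma}\label{lem:surface}
Given a rooted spanning tree of a connected graph of Euler genus at most $k$, there is a tree decomposition of the graph in which every bag is a union of at most $2k+3$ root paths.
\end{lemma}
\begin{proof}
We may assume that there are at least three vertices. Take a cellular embedding and triangulate it, allowing loops and parallel edges. The duals of the non-tree edges contain a spanning tree $F^*$ of the dual graph. By Euler's formula, at most $k$ edges are used by neither tree. The bag of a face consists of the root paths of its three corners and of the endpoints of these leftover edges.

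Every edge lies in a bag. A vertex $v$ that is not in all bags belongs exactly to the bags of the faces that touch its subtree. No leftover edge touches this subtree. So the closed walk around the subtree passes from face to face along $F^*$, except when it crosses the parent edge of $v$, which happens once. These faces are therefore connected in $F^*$.
\end{proof}

\begin{lemma}\label{lem:separator}
For every $r$ there is $p_r$ such that every $K_r$-minor free graph $H$ has a set $A(H)$ of at most $p_r$ vertices with the following property. Let $C\subseteq V(H)\setminus A(H)$ induce a connected graph, and let $F$ be any spanning tree of $H[C]$. Then there are at most $p_r$ paths of $F$ whose deletion from $H[C]$ leaves components with at most $|V(H)|/2$ vertices each. For fixed $r$, the set and the paths can be found in polynomial time.
\end{lemma}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:RS}, and assign each vertex to a node whose bag contains it. Let $X$ be the bag of a centroid. Every component of $H\setminus X$ has at most $|V(H)|/2$ vertices, and its neighbors form a clique in the torso of $X$. Let $A(H)$ be the apex set of this torso, and let $\Gamma=\Gamma_0\cup\dots\cup\Gamma_{k'}$ be the rest of the torso.

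Given $C$ and $F$, let $Y=C\cap X$. If $Y=\emptyset$, no paths are needed. Otherwise root $F$ at a vertex of $Y$, and join every other vertex of $Y$ to its nearest proper ancestor in $Y$. Each such pair is adjacent in $\Gamma$, because it is joined either by an edge or through a component of $H\setminus X$. We get a spanning tree $F'$ of $\Gamma[Y]$. The vertices of any path of $F'$ are covered by two paths of $F$.

\begin{claim}\label{clm:bags}
The graph $\Gamma[Y]$ has a tree decomposition in which each bag is covered by $O(k^3)$ paths of $F'$.
\end{claim}
\begin{proof}
If $Y$ contains no vortex vertex, let $F_0=F'$. Otherwise, delete the vortex vertices from $F'$. For each remaining component, restore one edge of $F'$ that joins it to a vortex vertex, which is necessarily a boundary vertex. Call the result $F_0$. In both cases $F_0$ is a forest contained in $F'\cap\Gamma_0$.

Extend $\Gamma_0$ as follows. Inside each disc, join consecutive boundary vertices, and add a new \emph{hub} adjacent to all of them. Then add edges to make the graph connected. The resulting graph $\Gamma^+$ has Euler genus at most $k$.

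The forest $F_0$ and the hub edges together form at most $k+1$ trees. These trees contain all boundary vertices and all of $Y\cap V(\Gamma_0)$. Extend them to a spanning tree of $\Gamma^+$. A path in the spanning tree meets each of these trees in a subpath. The subpath contains at most two boundary vertices, and its vertices in $Y$ are covered by two paths of $F'$. By Lemma~\ref{lem:surface}, $\Gamma^+$ has a tree decomposition in which each bag has $O(k^2)$ boundary vertices, and its part in $Y$ is covered by $O(k^2)$ paths of $F'$.

Whenever a bag contains a boundary vertex $b$, add $B(b)$ to it. Now every vortex edge lies in a bag. For a vortex vertex $v$, the boundary vertices $b$ with $v\in B(b)$ form a path in $\Gamma^+$. So the bags containing $v$ form a subtree, and we have a tree decomposition of $\Gamma\cup\Gamma^+$. Each bag gained $O(k^3)$ vertices, which we cover by single vertex paths. Restricting the bags to $Y$ proves the claim.
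\end{proof}

In this decomposition, assign each vertex of $Y$ to a node whose bag contains it. The neighbors in $Y$ of a component $K$ of $H[C]\setminus Y$ form a clique of $\Gamma[Y]$. Assign the vertices of $K$ to a node whose bag contains this clique. Let $Z$ be the bag of a centroid.

A component of $H[C]\setminus Z$ is either one of the components $K$, or has all its vertices assigned to a single branch at the centroid. In both cases it has at most $|V(H)|/2$ vertices. By Claim~\ref{clm:bags}, $Z$ is covered by $O(k^3)$ paths of $F$.
\end{proof}

\subsection{Constructing the selections}\label{sec:select}

The next lemma holds in every graph.

\begin{lemma}\label{lem:stages}
Let $C$ be a component of $G\setminus U_{j-1}$. One can find in polynomial time a rooted spanning tree $F$ of $G[C]$ such that the vertices of each root path of $F$ are covered by a $21$-sparse selection in round $j$.
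\end{lemma}
\begin{proof}
The successor edges inside $C$ form a forest. Call its trees \emph{basins}. A spoke stays in one basin, apart from its last vertex. A path in a basin is covered by the spokes from its two ends.

We grow sets $Y_0\subseteq Z_0\subseteq Y_1\subseteq Z_1\subseteq\cdots$. The set $Y_0$ consists of an arbitrary vertex of $C$, which is the root of $F$.
\begin{itemize}
\item $Z_i$ is the union of the basins that meet $Y_i$. Attach $Z_i\setminus Y_i$ by a forest of basin edges rooted at $Y_i$.
\item $Y_{i+1}$ is the set of vertices at rescaled distance at most $1$ from $Z_i$. Attach $Y_{i+1}\setminus Z_i$ by a $\lambda_j$-shortest path forest rooted at $Z_i$.
\end{itemize}
Every edge has rescaled length at most $1$, so the sets exhaust $C$. The \emph{stage} of a vertex is the first $i$ for which it belongs to $Z_i$. Stages are constant on basins.

Vertices at rescaled distance at most $1$ have stages that differ by at most $1$. A path of rescaled length at most $\Lambda$ splits greedily into at most $2\Lambda+1$ pieces of rescaled length at most $1$. Hence for $\Lambda\ge1$, a rescaled ball of radius $\Lambda$ meets at most $4\Lambda+3\le7\Lambda$ stages.

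A root path of $F$ visits the stages in decreasing order. In stage $i$ it follows a path $P_1$ inside a basin. If $i\ge1$, it then follows a path $P_2$ of rescaled length at most $1$, all of whose vertices except the last are in stage $i$. Select the spokes from the two ends of $P_1$. If $P_2$ is a single edge, this covers all vertices of the root path in stage $i$.

If $P_2$ has at least two edges, then each of them has rescaled length less than $1$. So for every $v\in P_2$,
\[
w(P_2)\le\tfrac\delta2\max_{u\in P_2}D_{j-1}(u)\le\tfrac\delta2\bigl(D_{j-1}(v)+w(P_2)\bigr),
\]
which gives $w(P_2)\le\delta D_{j-1}(v)$. Thus $P_2$ without its last vertex is a link. It starts at an end of $P_1$, and we select it too.

We selected at most three paths per stage, and the vertices in $C$ of each of them all belong to that stage. So the selection is $21$-sparse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
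Run the process of Section~\ref{sec:meta} with $L=2(\lfloor\log n\rfloor+1)$.

In an odd round, for every component $H$ outside the tree, select the spokes from the vertices of $A(H)$. This selection has at most $p_r$ members, so it is $p_r$-sparse.

In the following even round, each component $C$ is contained in $V(H)\setminus A(H)$ for one such $H$. Apply Lemma~\ref{lem:separator} to the tree $F$ of Lemma~\ref{lem:stages}. The resulting paths lie in $2p_r$ root paths of $F$. Take the union of the selections for these root paths, which is $42p_r$-sparse.

After these two rounds, all components that remain of $H$ have at most $|V(H)|/2$ vertices. Therefore $U_L=V$, and Theorem~\ref{thm:meta} applies with $p=42p_r$.

For the running time, let $w_{\min}$ be the smallest edge weight. By \eqref{eq:gap}, all types are at most $\log\frac{4\Delta L}{a\,w_{\min}}$, which is polynomial in the input size. The algorithm evaluates \eqref{eq:phi} only up to this index, on rational numbers of polynomial length. The limits $\phi_j$ are needed only in the analysis.
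\end{proof}

\section{Oblivious Buy-at-Bulk}

Corollary~\ref{cor:bab} follows from Theorem~\ref{thm:main} and the next lemma, which holds in every graph. Its proof uses the reduction to rent-or-buy costs of Goel and Estrin \cite{GE03}.

\begin{lemma}
Let $T$ be a \UST\ with stretch $\alpha$. Then routing along $T$ is a $2\alpha$-approximation for every instance of single-sink buy-at-bulk.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the multiset of demands. A concave cost is minimized at an extreme flow, so some optimal solution routes along a tree $T^*$. On $\{0,\dots,|\mathcal D|\}$, the function $f$ is a nonnegative combination of the functions $f_M(k)=\min\{k,M\}$. It therefore suffices to compare $T$ with $T^*$ under each $f_M$.

The edges of $T^*$ that carry at least $M$ units form, together with $o$, a tree $Q$. Let $W$ be its vertex set. The $f_M$-cost of $T^*$ is at least $M\cdot w(Q)+\sum_{x\in\mathcal D}d(x,W)$.

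Start with $S=W$. While some vertex $x$ has $d_T(x,T\{S\})>2\alpha\cdot d(x,W)$, add it to $S$. Each addition increases $w(T\{S\})$ by $d_T(x,T\{S\})$. So at the end,
\[
2\alpha\sum_{x\in S}d(x,W)\ \le\ w(T\{S\})\ \le\ \alpha\Bigl(w(Q)+\sum_{x\in S}d(x,W)\Bigr),
\]
which implies $w(T\{S\})\le2\alpha\cdot w(Q)$. The $f_M$-cost of $T$ is at most
\[
M\cdot w(T\{S\})+\sum_{x\in\mathcal D}d_T(x,T\{S\})\ \le\ 2\alpha\Bigl(M\cdot w(Q)+\sum_{x\in\mathcal D}d(x,W)\Bigr).\qedhere
\]
\end{proof}

\section{Conclusion and Open Problems}

For every fixed $r\ge4$, the worst case stretch of universal Steiner trees in $K_r$-minor free graphs is $\log n$ up to a $(\log\log n)^{O(1)}$ factor. The same tree serves all concave single-sink costs and nearly preserves distances to the root. Two questions remain.
\begin{enumerate}
\item Is stretch $O_r(\log n)$ possible? In our proof, the increment $a$ between consecutive slopes is about $1/\log\log n$, so that Lemma~\ref{lem:excess}(b) holds. A tight bound seems to require slopes that adapt to the location.
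\item Can the structure theorem be replaced by cop decompositions, as used in \cite{Fil24,CF25}, and can the dependence on $r$ be made polylogarithmic? The structure theorem enters only through Lemma~\ref{lem:separator}.
\end{enumerate}

\end{document}
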